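# Black rings in all dimensions, and black holes with only two Killing fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that stationary, asymptotically flat vacuum black holes with horizon $S^1\times S^{D-3}$ exist in every spacetime dimension $D\ge5$. In each such dimension we also construct examples whose Killing algebra is exactly two-dimensional. This proves a conjecture of Reall (2002) and shows that the higher-dimensional rigidity theorem is sharp. The solutions are obtained by desingularizing a rotating closed curve.

## 1. Introduction

### Known results

The Myers–Perry black holes [MP] exist in all dimensions and have spherical horizons. For $D=5$ there are further exact solutions, beginning with the black ring of Emparan and Reall [ER]. These rely on the symmetry $\mathbb R\times U(1)^{D-3}$, which is incompatible with asymptotic flatness when $D\ge6$. Two basic existence problems have remained open.

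**Do black rings exist for $D\ge6$?** They were constructed to first order in a matched asymptotic expansion by Emparan, Harmark, Niarchos, Obers and Rodríguez [EHNOR], and numerically for $D=6,7$ [KKR, DSW].

**Is the rigidity theorem sharp?** An analytic, nondegenerate, stationary rotating black hole has at least one rotational symmetry [HIW, MI]. All known exact solutions have $\lfloor (D-1)/2\rfloor$ commuting ones. Reall [Re, §2.1] conjectured:

> There exist stationary, asymptotically flat black hole solutions of the $D>4$ dimensional vacuum Einstein equations that admit exactly two commuting Killing vector fields.

Emparan, Harmark, Niarchos and Obers [EHNO] found candidates, the *helical black rings*. These solve the leading-order "blackfold" equations for a test string in flat space.

To my knowledge, no existence proof for the Einstein equations was known in either case.

### The result

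Write $D=n+4$ and $\mathbb R^{n+3}=\mathbb C^k\times\mathbb R^m$, where $m=n+3-2k\ge0$. Call positive integers $(N_1,\dots,N_k)$ *admissible* if either

* $k=1$ and $N_1=1$, or
* $k\ge2$, $\gcd(N_1,\dots,N_k)=1$, and $\gcd(N_i:i\ne j)\ge2$ for each $j$.

Examples are $(2,3)$ and $(6,10,15)$. For any $k\geq 2$ one can take the products of all but one of $k$ distinct primes. Admissible $N_j$ are necessarily distinct.

Let $A(z,x')=(iN_1z_1,\dots,iN_kz_k,0)$. The vector field $\xi=Ax$ generates a $U(1)$ action on Minkowski space $(\mathbb R_t\times\mathbb R^{n+3},\eta)$. Put $\omega=|S^{n+1}|$.

**Theorem.** *Let $D\ge5$ and let $(N_1,\dots,N_k)$ be admissible. For every sufficiently large $L$ there are a free $U(1)$ orbit $\Gamma\subset\mathbb C^k$ of length $2\pi L$, a closed tubular neighbourhood $\mathcal T$ of $\Gamma$, and a smooth Ricci-flat Lorentzian metric $g$ on $M=\mathbb R\times(\mathbb R^{D-1}\setminus\mathcal T)$ with the following properties.*

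*(a) The metric is invariant under time translations, $U(1)$ and $O(m)$. Moreover $\partial^l(g-\eta)=O(|x|^{3-D-l})$ for all $l$.*

*(b) The level sets of $t$ are Cauchy surfaces of $M$. The metric extends as a vacuum metric across a bifurcate Killing horizon with bifurcation surface $S^1\times S^{D-3}$, and $M$ is the domain of outer communications of the extension.*

*(c) The Killing algebra of $(M,g)$ is exactly $\mathbb R\partial_t\oplus\mathbb R\xi\oplus\mathfrak{so}(m)$.*

*(d) As $L\to\infty$, the mass, the angular momentum associated with $\xi$, and the angular velocity of the horizon satisfy*
$$\mathfrak M\sim\tfrac12(n+2)\,\omega L,\qquad \mathfrak J\sim\tfrac12\sqrt{n+1}\,\omega L^2,\qquad \Omega\sim(n+1)^{-1/2}L^{-1}.$$

Taking $k=1$ gives **black rings in every dimension $D\ge6$**. In these dimensions, singly spinning Myers–Perry black holes exist for every positive mass and every angular momentum. So black hole uniqueness fails in each of them.

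Taking $k=\lfloor(D-1)/2\rfloor$ gives $m\le1$, so **Reall's conjecture holds in every dimension $D\ge5$**, with a connected nondegenerate horizon.

We make no claim about uniqueness or stability of these solutions, or about inadmissible weights.

### Method

We follow the desingularization principle that Chen, Walsh and Wheeler [CWW] used to turn point vortex equilibria into hollow vortices. One opens the singular set of an equilibrium into holes and solves the equation modulo a finite-dimensional cokernel. One then identifies that cokernel with the force balance of the singular model, and uses identities coming from invariance to remove the auxiliary terms. Here the hole is a horizon and the identity is the Bianchi identity.

The gauge and the horizon conditions are those of [AKW]. Related reductions were recently used to glue small static black holes into backgrounds with positive cosmological constant [LR, Mc]. In particular, [LR] also uses cut-off displacement modes as sources.

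Unlike the equilibria in [CWW], ours are degenerate. The leading-order balance fixes the speed of the string but leaves $k-1$ ratios of radii undetermined. We let these ratios range over a simplex so large that, on each face, distinct strands of the helix come close together. Their mutual attraction then dominates every error term, and Brouwer's theorem gives an equilibrium in the interior.

**Conventions.** We fix $\delta=1/4$ and a smooth cutoff $0\le\chi\le1$ equal to $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. The flat Laplacian is $\Delta_0$. Asymptotic expansions in $r$ may be differentiated, each derivative gaining $r^{-1}$. We use the following standard fact about the Newtonian potential.

**(E)** *On an exterior domain of $\mathbb R^N$, $N\ge3$, suppose that $v=O(r^a)$ with $a<1$, and that $\Delta_0v=O(r^{-2-b})$ with $0<b<N-1$ and $b\neq N-2$. Then $v=c_0+c_1r^{2-N}+O(r^{-b})$.*

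## 2. The black string

For $y\in\mathbb R^{n+2}$ with $r=|y|>1$, the black string metric is
$$g_s=-V^2dT^2+dZ^2+b,\qquad V=\frac{1-r^{-n}}{1+r^{-n}},\qquad b=(1+r^{-n})^{4/n}dy^2 .$$
It is Ricci-flat, with surface gravity $\kappa=n\,2^{-1-2/n}$. With $\eta_0=-dT^2+dZ^2+dy^2$,
$$g_s=\eta_0+r^{-n}S+O(r^{-2n}),\qquad S=4\big(dT^2+\tfrac1n dy^2\big).$$
The trace reversal of $S$ is
$$\Theta=S-\tfrac12(\operatorname{tr}S)\eta_0=\tfrac4n\big((n+1)dT^2-dZ^2\big).$$

On tensors whose components do not depend on $T$, the substitution $T=-i\tau$ commutes with contractions, covariant derivatives and curvature. We call it Wick rotation. It turns $g_s$ into $g_E+dZ^2$, where $g_E=V^2d\tau^2+b$. If $\tau$ has period $2\pi/\kappa$, then $g_E$ is a complete analytic metric on $\mathbb R^2\times S^{n+1}$, with polar coordinates $(V,\kappa\tau)$ on $\mathbb R^2$. The set $\{V=0\}$ is called the bolt.

A smooth, rotation-invariant, complex symmetric tensor near the bolt has the form
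$$\alpha_1(dV^2+\kappa^2V^2d\tau^2)+\alpha_2(VdV)^2+\alpha_3(VdV)(V^2d\tau)+(VdV)\,\alpha_4+(V^2d\tau)\,\alpha_5+\alpha_6. \tag{2.1}$$
Here the $\alpha_i$ are functions, one-forms and a symmetric tensor on $\mathbb R_Z\times S^{n+1}$. They depend smoothly on $V^2$, and analytically if the tensor is analytic.

**Displacement modes.** The function $f_j=a(r)y_j/r$ is $g_E$-harmonic when
$$\big(r^{n+1}(1-r^{-2n})a'\big)'=(n+1)r^{n-1}(1-r^{-2n})a .$$
The solution that is regular and positive at $r=1$ is increasing. The exponents at infinity are $1$ and $-n-1$, so we can normalize it to get $f_j=y_j+O(r^{-n})$.

Put $K_j=\nabla^2f_j$. Since the metric is Ricci-flat, $K_j$ is trace-free, divergence-free, and annihilated by the Lichnerowicz Laplacian $\Delta_L$. Writing $H^0=r^{-n}S$, we have
$$K_j=K_j^0+O(r^{-n-2}),\qquad (K_j^0)_{\mu\nu}=\tfrac12\big(\partial_jH^0_{\mu\nu}-\partial_\mu H^0_{j\nu}-\partial_\nu H^0_{j\mu}\big). \tag{2.2}$$

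The next lemma is a linearized uniqueness theorem. Compare the mode analysis in [IK]. Our proof linearizes an identity of Israel–Robinson type [Ro].

**Lemma 1.** *Let $h$ be a smooth symmetric tensor on $(\mathbb R^2\times S^{n+1}\times\mathbb R,\ g_E+dZ^2)$, invariant under $\partial_\tau$ and $\partial_Z$. If $\Delta_Lh=0$ and $h=O(r^{-\delta})$, then $h\in\operatorname{span}(K_1,\dots,K_{n+2})$.*

*Proof.* We may take $h$ real. Any decaying invariant tensor $v$ with $\nabla^*\nabla v=0$ vanishes, because $|v|^2$ is subharmonic. This applies to $h(\partial_Z,\cdot)$, $\operatorname{tr}h$ and $\operatorname{div}h$. Hence $h$ is a trace-free, divergence-free solution of the linearized Einstein equations at $g_E$.

Applying (E) twice gives $h=c\,r^{-n}+O(r^{-n-3/4})$ for a constant matrix $c$. The divergence condition forces $c_{j\mu}=0$, and the trace condition then forces $c_{\tau\tau}=0$. So $h=O(r^{-n-3/4})$. We treat the odd and even parts under $\tau\mapsto-\tau$ separately.

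*Odd part.* Here $h=2V^2d\tau\cdot a$, where the one-form $a$ is smooth up to $r=1$ by (2.1). The linearized Einstein equation and the divergence condition read
$$\operatorname{div}_b(V^3da)=0,\qquad \operatorname{div}_b(V^3a)=0 .$$
Pairing the first equation with $a$ gives $da=0$. Thus $a=d\phi$ with $\phi=O(r^{1/4-n})$. Pairing the second with $\phi$ gives $a=0$. In both cases the boundary term at infinity is $O(r^{1/2-n})$.

*Even part.* Here $h=2V\dot Vd\tau^2+\dot b$ solves the linearization of the static equations $\Delta_bV=0$ and $V\mathrm{Ric}_b=\nabla^2V$.

For a solution of the static equations, put $\varpi=|\nabla V|$ and $\nu=\nabla V/\varpi$. Let $\mathrm{II}$ be the second fundamental form of the level sets of $V$, and $\mathrm{II}^\circ$ its trace-free part. Then
$$\operatorname{tr}\mathrm{II}=-\partial_\nu\log\varpi,\qquad V\,\mathrm{Ric}_b(\nu,\cdot)=d\varpi . \tag{2.3}$$
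Bochner's formula gives
$$\Delta_b\log\varpi=|\mathrm{II}^\circ|^2-\tfrac n{n+1}(\partial_\nu\log\varpi)^2+V^{-1}\varpi\,\partial_\nu\log\varpi .$$
Therefore the function $\varphi=\log\big(\varpi/[\kappa(1-V^2)^{(n+1)/n}]\big)$ satisfies
$$\Delta_b\varphi-\Big(\frac1V+\frac{4V}{1-V^2}\Big)\langle\nabla V,\nabla\varphi\rangle=|\mathrm{II}^\circ|^2-\tfrac n{n+1}(\partial_\nu\varphi)^2 .$$

On the background, $\varphi=0$ and $\mathrm{II}^\circ=0$. So the variation $\dot\varphi$ solves this equation with right side zero. It is $O(r^{-3/4})$ at infinity. It vanishes at $r=1$, because (2.1) gives $2\dot V/V=\dot b(\nu,\nu)$ there. By the maximum principle, $\dot\varphi=0$.

Now write $b=ds^2+\bar r^2\mathring g$, with $\mathring g$ the round metric. Define a vector field $Y$ by
$$Y^s=\dot V/\varpi,\qquad \bar r^2\mathring g_{AB}\,\partial_sY^B=\dot b_{sA}-\partial_AY^s,\qquad Y^B\to0\text{ at infinity}.$$
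It is bounded near $r=1$, and $|Y|=O(r^{1/4})$. The tensor $h-\mathcal L_Yg_E$ has no $\tau\tau$ or $sA$ components. Since $\dot\varphi=0$, it has no $ss$ component either. It therefore equals $\bar r^2q(s)$, where $q(s)$ is a symmetric tensor on the sphere and $q\to0$ at infinity.

In this gauge neither $V$ nor $\varpi$ varies. So (2.3) and the Codazzi equation show that $\partial_sq$, and hence $q$, is trace-free and divergence-free. The remaining linearized equation is then
$$-(V\bar r^{n+1})^{-1}\partial_s(V\bar r^{n+1}\partial_sq)+\bar r^{-2}(\mathring\nabla^*\mathring\nabla+2)q=0 .$$
On each sphere, $\mathcal L_Yg_E$ is $L^2$-orthogonal to all trace-free, divergence-free tensors. Thus $q$ is an orthogonal projection of $\bar r^{-2}h$, and it inherits the decay and boundary regularity of $h$. Multiplying the equation by $V\bar r^{n+1}q$ and integrating gives $q=0$.

So $h=\mathcal L_Yg_E$, and the trace and divergence conditions give $\nabla^*\nabla Y=0$ off the bolt. The bolt has codimension two and $Y$ is bounded near it, so $Y$ extends smoothly. By (E), $Y$ tends to a constant vector $\sum c_j\partial_{y_j}$. The field $Y-\sum c_j\nabla f_j$ is harmonic and decays, so it vanishes. Hence $h=2\sum c_jK_j$. ∎

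## 3. The approximate solution

### Parameters

Define $\rho$, $R$ and $d$ by
$$L=\rho^{2n+1},\qquad R=\rho^{5/4},\qquad d^{\,n+1}=L\rho^{1/8}.$$
Then $\rho^{3/2}\le d\le\rho^2\le L/\rho$. The string will have radius $1$, the gluing takes place at radius $\rho$, and distinct strands stay at distance $\gtrsim d$.

The parameters are a point $p\in\mathbb R^k\subset\mathbb C^k$ and a rapidity $\alpha>0$, subject to
$$\sum_jN_j^2p_j^2=L^2,\qquad p_j\ge d,\qquad \beta:=\tfrac8n(n\sinh^2\alpha-1)\in[-\tfrac1n,\tfrac1n]. \tag{3.1}$$
Unless stated otherwise, estimates are uniform in these parameters and in large $\rho$.

Let $G=\mathbb R\times U(1)$. Let $\mathcal G$ be the group generated by $G$, $O(m)$ and the reflection $\iota(t,z,x')=(-t,\bar z,x')$. From now on, "invariant" means $\mathcal G$-invariant.

### The curve

Put $\gamma(\psi)=e^{\psi A}p$. Its image $\Gamma$ has arclength $s=L\psi$ and unit tangent $e(\psi)=A\gamma(\psi)/L$. Let $\sigma=\operatorname{dist}(x,\Gamma)$ and $\psi_0=1/(2\max N_j)$. Taylor's formula and $\gcd(N_j)=1$ give, respectively,
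$$|\gamma-p-se(0)|\le|s|/4\quad(|\psi|\le\psi_0),\qquad |\gamma-p|\gtrsim d\quad(\psi_0\le|\psi|\le\pi). \tag{3.2}$$

Some $p_j$ is $\gtrsim L$. Projecting to that coordinate plane shows that a ball of radius $a$ contains length $\lesssim a$ of $\Gamma$. A dyadic decomposition then gives, for each fixed $b>1$,
$$\int_\Gamma|x-\gamma|^{-b}ds\asymp\sigma^{1-b}(1+\sigma/L)^{-1}. \tag{3.3}$$

### The far field

At $o=(0,p)$ choose an $\eta$-orthonormal frame, depending continuously on the parameters, as follows. Put
$$E^0_T=\cosh\alpha\,\partial_t+\sinh\alpha\,e(0),\qquad E^0_Z=\sinh\alpha\,\partial_t+\cosh\alpha\,e(0).$$
Let $E^0_1,\dots,E^0_k$ be the standard basis of $\mathbb R^k$. Complete the frame with bases of $i\mathbb R^k\cap e(0)^\perp$ and of $\mathbb R^m$.

This frame identifies $S$ with a constant tensor on Minkowski space. Let $S_\psi$ be its image under $e^{\psi A}$. It is a smooth function of $\alpha$ and $e(\psi)$ alone. Define, in Cartesian components,
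$$H(x)=c_n\int_{-\pi}^{\pi}\frac{S_\psi\,L\,d\psi}{|x-\gamma(\psi)|^{n+1}},\qquad c_n^{-1}=\int_{\mathbb R}\frac{ds}{(1+s^2)^{(n+1)/2}} .$$
The tensor $H$ is invariant and harmonic off $\Gamma$, and $|\partial^lH|\lesssim\sigma^{-n-l}$.

The trace reversal of $S_\psi$ is tangent to $\operatorname{span}(\partial_t,e)$, and its $e\otimes e$ coefficient is $\beta/2$. Integrating by parts along $\Gamma$ therefore gives
$$\operatorname{div}\big(H-\tfrac12(\operatorname{tr}H)\eta\big)=\frac{c_n\beta}2\int_\Gamma\frac{de/ds}{|x-\gamma|^{n+1}}\,ds=O(L^{-1}\sigma^{-n}). \tag{3.4}$$

Split $H=H^{\rm near}+H^{\rm far}$ according to whether $|\psi|\le\psi_0$ or not. By (3.2) and the length bound, $|\partial^lH^{\rm far}|\lesssim d^{-n-l}$ on a ball of radius $cd$ about $p$.

### Coordinates near the curve

Apply Gram–Schmidt to $E^0_T,E^0_Z,E^0_1,\dots$ with respect to $\eta+H^{\rm far}(p)$. This gives a frame $E_\mu=E_\mu^0+O(d^{-n})$. The vectors $E_T,E_Z$ are the values at $o$ of Killing fields $\xi_T,\xi_Z\in\operatorname{span}(\partial_t,\xi)$. Set
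$$\Phi(T,Z,y)=\exp(T\xi_T+Z\xi_Z)\cdot\Big(o+\sum_i y_iE_i\Big).$$

The map $\Phi$ induces an embedding of $G\times\{r\le4R\}$. Indeed, by (3.2) a group element carrying one point of the slice $\{T=Z=0,\ r\le4R\}$ to another has $|T|+|Z|\lesssim R$. On that range $\Phi$ is $C^1$-close to an affine isomorphism. In this tube $\sigma=(1+o(1))r$.

The tensor $H^{\rm far}(p)$ is fixed by $\iota$ and $O(m)$. Hence $\iota$ reverses the coordinates $T,Z,y_{k+1},\dots,y_{2k-1}$, and $O(m)$ acts on the last $m$ coordinates. In particular, $g_s$ defines an invariant metric on the tube, and the invariant displacement modes are spanned by $K_1,\dots,K_k$.

Let $M$ be the complement of $\{r\le1\}$ in Minkowski space. Consider the mismatch $U=\Phi^*(\eta+H)-g_s$, whose components depend only on $y$.

**Lemma 2.** *For $\rho\le r\le4R$ we have $U=\ell+U_s+U'$, where*

* *$\ell=O(r/L)$ is the linear Taylor term at $y=0$ of the components of $\Phi^*(\eta+H^{\rm far})$ along $T=Z=0$;*
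* *$U_s=\eta_0+r^{-n}S-g_s=O(r^{-2n})$ is $O(n+2)$-invariant;*
* *$U'=O\big(d^{-n}r^{-n}+L^{-1}\log L+r^2/(Ld)\big)$.*

*In particular, $U=O(r/L)$ on this range.*

*Proof.* We work on $T=Z=0$. The components of $\Phi^*(\eta+H^{\rm far})$ equal $\eta_0$ at $y=0$, by the choice of frame. Their first derivatives are $O(L^{-1}+d^{-n-1})=O(1/L)$, and their second derivatives are $O(1/(Ld))$.

In $H^{\rm near}$, replace the arc by its full tangent line and $S_\psi$ by $S$. The curve moves by $O(s^2/L)$ and the tensor changes by $O(|s|/L)$. By (3.2), the error is
$$\lesssim\int_{|s|\le L}\frac{|s|}{L}(r+|s|)^{-n-1}ds+L^{-n}\lesssim L^{-1}\log L ,$$
and derivatives are estimated in the same way. The line integral equals $S\,\operatorname{dist}(x,\text{line})^{-n}$. Its pullback is $r^{-n}\big(S+O(d^{-n}+r/L)\big)$. The last assertion follows from $\rho^{-2n}=\rho/L$. ∎

Put $\vartheta=1-\chi(r/\rho)$ and define the invariant Lorentzian metric
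$$g_0=g_s+\vartheta U\quad\text{on }\{r\le4R\},\qquad g_0=\eta+\chi(|x|/2L)\,H\quad\text{elsewhere}.$$
It equals $g_s$ for $r\le\rho$ and $\eta$ for $|x|\ge4L$. Outside $\{r<2\}$ it satisfies $|\partial^l(g_0-\eta)|\lesssim\sigma^{-n-l}$.

## 4. Linear theory

### An auxiliary Riemannian manifold

Let $u$ be the $g_0$-unit timelike field proportional to $(1-\vartheta)\partial_T+\vartheta\partial_t$, where $\vartheta=1$ outside the tube. It is tangent to the $G$-orbits. Put $\hat g=g_0+2u^\flat\otimes u^\flat$.

Divide $M$ by the group generated by $\exp(2\pi\xi_T/\kappa)$ and add the bolt at $r=1$. This gives a smooth complete Riemannian manifold $(\hat M,\hat g)$, on which $\hat g=g_E+dZ^2$ for $r\le\rho$.

For a covariant tensor $h$, let $Wh$ be obtained by applying, in each slot, the map that multiplies $u$ by $-i$ and fixes $u^\perp$. On $r\le\rho$ this is Wick rotation. Regularity of $h$ at the horizon will mean regularity of $Wh$ on $\hat M$. This condition is preserved under complex conjugation of $h$, which near the bolt corresponds to conjugating $Wh$ and reflecting $\tau$.

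### Norms

For an invariant tensor $h$, define a pointwise norm $|h|_l$ as follows.

* At points with $r<2$, it is the $C^{l,1/2}$ norm of $Wh$ on $\{r\le3\}\subset\hat M$.
* Elsewhere, it is the $C^{l,1/2}$ norm of the Cartesian components on the ball of radius $\sigma/10$, rescaled to unit size.

Put
$$w=\sigma^{-\delta}(1+\sigma/L)^{-1},\qquad \|h\|_2=\sup\frac{|h|_2}{w},\qquad \|f\|_0=\sup\frac{\sigma^2|f|_0}{w}.$$
Let $\mathcal X$ and $\mathcal Y$ be the corresponding Banach spaces of real invariant symmetric tensors.

The tensor $\mathrm{Ric}(g_0)$ is supported where $\rho\lesssim\sigma\lesssim L$. There
$$\sigma^2|\mathrm{Ric}(g_0)|_0\lesssim\sigma^{-2n}+L^{-1}\sigma^{1-n}.$$
For $\rho\le r\le2\rho$ this follows from Lemma 2. Further out it follows from $\Delta_0H=0$ and (3.4), and in the outer cutoff region from $H=O(L^{-n})$. Note that
$$\sigma^{1+\delta-n}\lesssim\rho^{3/4}\qquad\text{for }1\lesssim\sigma\lesssim L. \tag{4.1}$$
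Hence
$$\|\mathrm{Ric}(g_0)\|_0\lesssim\rho^{-2n+\delta}. \tag{4.2}$$

### The exterior estimate

**Lemma 3.** *There is $\varepsilon_0>0$ with the following property. Let $100\le R_0\le\rho$, and let $\tilde w$ be either $w$ or $\sigma^{-\delta}$. Consider a system*
$$\mathcal D=\Delta_0+a_2\partial^2+\sigma^{-1}a_1\partial+\sigma^{-2}a_0$$
*with $|a_i|_0\le\varepsilon_0$ on $\{\sigma\ge R_0/2\}\subset\mathbb R^{n+3}$. If $v\in C^{2,1/2}_{\rm loc}$ and $v/\tilde w$ is bounded, then*
$$\sup_{\sigma\ge R_0}\frac{|v|_2}{\tilde w}\lesssim\sup_{\sigma\ge R_0/2}\frac{\sigma^2|\mathcal Dv|_0}{\tilde w}+R_0^\delta\sup_{R_0/2\le\sigma\le R_0}|v| .$$

*Proof.* Let $B(x)=\int_\Gamma|x-\gamma|^{-1-\delta}ds$. By (3.3), $B\asymp w$ and
$$-\Delta_0B=(1+\delta)(n-\delta)\int_\Gamma|x-\gamma|^{-3-\delta}ds\asymp\sigma^{-2}w .$$
The function $B+(L^2+|x|^2)^{-\delta/2}$ has the same two properties for the weight $\sigma^{-\delta}$. The maximum principle, applied to each component of $v$, gives
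$$\sup_{\sigma\ge R_0}\frac{|v|}{\tilde w}\lesssim\sup_{\sigma\ge R_0}\frac{\sigma^2|\Delta_0v|}{\tilde w}+R_0^\delta\sup_{\sigma=R_0}|v| .$$
Combine this with the scaled interior Schauder estimate for $\mathcal D$. The term $(\mathcal D-\Delta_0)v$ is absorbed when $\varepsilon_0$ is small. ∎

### The uniform inverse

Let $P=\frac12\Delta_L=-\frac12\Box+(\text{curvature terms})$ be half the Lichnerowicz operator of $g_0$, and let $P_s$ be the same operator for $g_s$. Fix $R_0$, independent of $\rho$, so large that $-2P$ and $\Box_{g_0}$, acting on $t$-independent tensors, satisfy the hypothesis of Lemma 3 with $\varepsilon_0/2$.

For tensors on the string put
$$(h,h')=\int_{r>1}\langle h,h'\rangle_{g_s}\,V\,d\mathrm{vol}_b .$$
This pairing is unchanged by Wick rotation. So $P_s$ is formally symmetric, with no boundary term at the horizon. Put $\tilde K_j=\chi(r/2)K_j$. By spherical symmetry, $(\tilde K_i,K_j)=c_*\delta_{ij}$ with $c_*>0$.

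**Proposition 4.** *For large $\rho$, the map*
$$\mathcal X\times\mathbb R^k\to\mathcal Y\times\mathbb R^k,\qquad(h,\lambda)\mapsto\Big(Ph-\sum_{j\le k}\lambda_j\tilde K_j,\ \big((h,\tilde K_j)\big)_{j\le k}\Big)$$
*is an isomorphism with uniformly bounded inverse. Also $\|X\|_2\lesssim\|\Box_{g_0}X\|_0$ for invariant one-forms with $\|X\|_2<\infty$.*

*Proof.* Lemma 3 and Schauder estimates on the Wick-rotated string give
$$\|h\|_2\lesssim\|Ph\|_0+\sup_{r\le4R_0}|h|_{\hat g}. \tag{4.3}$$

Suppose the uniform estimate fails. Then there are $\rho\to\infty$ and pairs $(h,\lambda)$ with $\|h\|_2+|\lambda|=1$ whose images tend to zero. A subsequence converges, in $C^2$ on compact subsets of the Wick-rotated string, to a solution of
$$P_sh=\sum\lambda_j\tilde K_j,\qquad h=O(r^{-\delta}),\qquad (h,\tilde K_j)=0\quad(j\le k).$$
Pair the equation with $K_j$. The boundary term at infinity is $O(r^{-1-\delta})$, so $\lambda=0$. By Lemma 1 and invariance, $h$ is a combination of $K_1,\dots,K_k$. The orthogonality conditions give $h=0$. This contradicts (4.3).

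The same argument proves the estimate for one-forms. There the limit is a decaying solution of $\nabla^*\nabla X=0$, and so vanishes.

It remains to show that, for fixed $\rho$, the operator $P:\mathcal X\to\mathcal Y$ has index zero. We may complexify. First, $\hat\nabla^*\hat\nabla$ is an isomorphism $W\mathcal X\to W\mathcal Y$. It is injective by the maximum principle. For surjectivity, note that on the flat end it acts on invariant tensors as $-\Delta_0$ on $\mathbb R^{n+3}$, and that $w\asymp|x|^{-1-\delta}$ with $0<1+\delta<n+1$. The Newtonian potential thus reduces the problem to compactly supported data. For such data, Hardy's inequality and the Lax–Milgram lemma give an invariant solution, which is $O(|x|^{-n-1})$.

Second, $g_0^{-1}=\hat g^{-1}-2u\otimes u$, and $\nabla_u$ acts algebraically on $G$-invariant tensors. Hence on such tensors $2P-W^{-1}\hat\nabla^*\hat\nabla W$ has order at most one. It vanishes for $r\le\rho$ and for $|x|\ge4L$, so it is compact. ∎

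## 5. The nonlinear problem

For $g=g_0+h$, define the DeTurck field and the gauged Einstein operator by
$$X=\operatorname{tr}_g(\nabla^g-\nabla^{g_0}),\qquad \mathcal E(h)=\mathrm{Ric}(g)-\tfrac12\mathcal L_Xg=\mathrm{Ric}(g_0)+Ph+Q(h).$$
Then $Q(0)=0$, and for small $h,h'$,
$$\sigma^2|Q(h)-Q(h')|_0\lesssim(|h|_2+|h'|_2)\,|h-h'|_2 .$$
Near the horizon this is the usual estimate, applied to the complex metric $\hat g+Wh$.

Since $w\lesssim1$, Proposition 4, (4.2) and the contraction principle give a solution of
$$\mathcal E(h)=\sum_{j\le k}\lambda_j\tilde K_j,\qquad (h,\tilde K_j)=0,\qquad \|h\|_2+|\lambda|\lesssim\rho^{-2n+\delta}. \tag{5.1}$$
It is the only solution of these two equations in a ball whose radius is independent of $\rho$.

The equation is elliptic: after Wick rotation on $r<\rho$, and as an equation in $x$ on $\sigma>R_0$. So $Wh$ is smooth, and for fixed $\rho$ it obeys weighted bounds on all derivatives.

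For fixed $\rho$, the multiplier $\lambda$ depends continuously on $(\alpha,p)$. Indeed, along a convergent sequence of parameters, the solutions subconverge in $C^2_{\rm loc}$ in the string and Cartesian charts. The limit is a small solution of (5.1), and uniqueness identifies it.

**Lemma 5.** *If $\lambda=0$, then $X=0$ and $\mathrm{Ric}(g)=0$.*

*Proof.* The contracted Bianchi identity applied to $\mathrm{Ric}(g)=\frac12\mathcal L_Xg$ gives $\Box_gX^\flat+\mathrm{Ric}_g(X)=0$. By (4.2) and (5.1), this operator differs from $\Box_{g_0}$ by $o(1)$ in operator norm. Since $\|X^\flat\|_2<\infty$, Proposition 4 gives $X=0$. ∎

## 6. The force

In this section the indices $a,b$ range over $T,Z$. Put $q(\psi)=\Theta^{ab}S_\psi(E_a^0,E_b^0)$ and
$$I_j=(n+1)c_n\int_{\psi_0\le|\psi|\le\pi}q(\psi)\,\frac{p_j(1-\cos N_j\psi)}{|p-\gamma(\psi)|^{n+3}}\,L\,d\psi .$$

**Proposition 6.** *The normalized multipliers $F_j=4c_*\lambda_j/(n\omega)$ satisfy*
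$$F_j=\beta\,\frac{N_j^2p_j}{L^2}-I_j+O(L^{-1}\rho^{-1/4}).$$

The first term is centrifugal force minus tension, and $\beta=0$ is the balance condition of [EHNOR, EHNO]. The second term is the attraction of the other strands.

*Proof.* On $r\le2R$,
$$\mathcal E(h)=\mathrm{Ric}'_{g_s}(\vartheta U)+P_sh+O\big(r^{-2}(|\vartheta U|_2+|h|_2)^2\big),$$
where the prime denotes linearization. Pair (5.1) with $\chi(r/R)K_j$. The right side gives $c_*\lambda_j$. Since $K_j=O(r^{-n-1})$, a term of size $r^{-2}\phi(r)$ on the left contributes $O(\int\phi\,r^{-2}dr)$. The contributions are as follows.

1. The quadratic terms contribute $O(R/L^2+\rho^{-4n+2\delta})$.
2. For $P_sh$, integrate by parts and use $P_sK_j=0$. Only $R\le r\le2R$ contributes, giving $O(\rho^{-2n+\delta}R^{-1-\delta})=O(L^{-1}(\rho/R)^{1+\delta})$.
3. The term $\vartheta U_s$ contributes zero, since it is even under $y\mapsto-y$ and $K_j$ is odd.
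4. The term $\vartheta U'$ contributes $O\big(d^{-n}\rho^{-n-1}+(L\rho)^{-1}\log L+R/(Ld)\big)$.

Each of these is $O(L^{-1}\rho^{-1/4})$.

There remains $\vartheta\ell$. By (2.2), replacing $g_s$ by $\eta_0$ and $K_j$ by $K_j^0$ costs $O(1/(L\rho))$. This leaves
$$\mathcal I=\int\langle\mathrm{Ric}'_{\eta_0}(\vartheta\ell),K^0_j\rangle\,dy .$$
The integrand is supported in $\rho\le r\le2\rho$, because $\ell$ is linear.

As $K^0_j$ is trace-free, we may replace $\mathrm{Ric}'$ by the linearized Einstein tensor $\mathrm{Ein}'$. This tensor is divergence-free, so the last two terms of $K^0_j$ in (2.2) drop out. Moreover, $\mathrm{Ein}'(\vartheta\ell)=-\mathrm{Ein}'((1-\vartheta)\ell)$. The operator $\mathrm{Ein}'$ is formally symmetric, and as distributions
$$\mathrm{Ein}'(H^0)=-\tfrac12\Delta_0(r^{-n}\Theta)=\tfrac{n\omega}2\,\Theta\,\delta_{y=0}.$$
Therefore
$$\mathcal I=-\tfrac12\big\langle\partial_j\mathrm{Ein}'(H^0),(1-\vartheta)\ell\big\rangle=\tfrac{n\omega}4\,\Theta^{ab}\partial_j\ell_{ab}.$$

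By definition, $\partial_j\ell_{ab}$ is the derivative at $o$, along $E_j$, of the function $(\eta+H^{\rm far})(\xi_a,\xi_b)$. Replacing the frame $E$ by $E^0$ costs $O(d^{-n}/L)$. So does discarding the derivatives of $\xi_a,\xi_b$ in the $H^{\rm far}$ term. The $\eta$ term then gives
$$\tfrac4n\big((n+1)\sinh^2\alpha-\cosh^2\alpha\big)\,\partial_j\frac{|Ax|^2}{L^2}\Big|_{x=p}=\beta\,\frac{N_j^2p_j}{L^2}.$$
The $H^{\rm far}$ term gives $-I_j$, by differentiation under the integral. ∎

## 7. Balancing

**Lemma 7.** *We have $|p_jI_j|\lesssim d^{-n}$. If $k\ge2$ and $p_j=d$, then $I_j\ge c\,d^{-n-1}$ with $c>0$ independent of $\rho$.*

*Proof.* The first bound follows from $2p_j^2(1-\cos N_j\psi)\le|p-\gamma(\psi)|^2$, together with (3.2) and the length bound.

For the second, note that $q(0)=16(n+1)/n$ and
$$|q(\psi)-q(0)|\lesssim|e(\psi)-e(0)|\lesssim|\gamma(\psi)-p|/L .$$
So $q\ge q(0)/2$ wherever $|\gamma-p|\le c'L$, and the integrand is nonnegative there. The rest of the curve contributes $O(L^{-n-1})$.

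Let $\psi_j=2\pi/\gcd(N_i:i\ne j)$. By admissibility, $\psi_j\in(\psi_0,\pi]$. Also $e^{iN_l\psi_j}=1$ for $l\neq j$, while $e^{iN_j\psi_j}\ne1$. On the interval $\psi_j-d/L\le\psi\le\psi_j$ we thus have $|\gamma-p|\le3d$ and $1-\cos N_j\psi\gtrsim1$. This interval contributes $\gtrsim d^{-n-1}$. ∎

Use $\beta$ and $\mu_j=N_j^2p_j^2/L^2$ as coordinates. The parameter set (3.1) becomes the convex polytope
$$\mathcal P=[-\tfrac1n,\tfrac1n]\times\Big\{\mu:\ \sum\mu_j=1,\ \ \mu_j\ge N_j^2d^2/L^2\Big\}.$$
Put $\Sigma=\sum_jp_jF_j$. By Proposition 6 and Lemma 7,
$$\Sigma=\beta+O(\rho^{-1/4}). \tag{7.1}$$
Consider the continuous vector field
$$\mathcal V=\big(\Sigma,\ (p_jF_j-\mu_j\Sigma)_{j\le k}\big).$$
Its last $k$ components sum to zero, so it is tangent to the affine span of $\mathcal P$.

By (7.1), $\mathcal V$ points strictly outward on the faces $\beta=\pm1/n$. For $k=1$ these are the only faces. For $k\ge2$, on the face $p_j=d$ we have, using $d^{-n-1}=L^{-1}\rho^{-1/8}$,
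$$p_jF_j-\mu_j\Sigma\le\frac dL\Big(-c\rho^{-1/8}+C\rho^{-1/4}+C\frac dL\Big)<0 .$$
So $\mathcal V$ points strictly outward on every face. By Brouwer's theorem it has a zero in $\mathcal P$. There $\Sigma=0$, and hence every $F_j$ vanishes.

Fix such a parameter. By Lemma 5, **$g$ is Ricci-flat**. By (7.1), $\sinh^2\alpha\to1/n$ as $\rho\to\infty$.

## 8. Proof of (a), (b) and (d)

**Infinity.** Fix $\rho$. For $|x|\ge4L$ we have $g_0=\eta$ and $X=0$, so the Cartesian coordinates are harmonic. If $g-\eta=O(|x|^{-a})$, the vacuum equations give $\Delta_0(g-\eta)=O(|x|^{-2-2a})$. Starting from $a=1+\delta$ and iterating (E) gives $g-\eta=O(|x|^{-n-1})$. Elliptic estimates control the derivatives. This proves (a).

**The horizon.** Near the bolt, $Wg$ solves an analytic elliptic system, so it is analytic [Mo]. Write it in the form (2.1), undo the Wick rotation, and set
$$x_0=V\sinh\kappa T,\qquad x_1=V\cosh\kappa T .$$
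The building blocks of (2.1) become
$$V^2=x_1^2-x_0^2,\qquad dV^2-\kappa^2V^2dT^2=dx_1^2-dx_0^2,$$
$$VdV=x_1dx_1-x_0dx_0,\qquad \kappa V^2dT=x_1dx_0-x_0dx_1 .$$
Thus $g$ extends analytically to a collar $\{|x_1^2-x_0^2|<\varepsilon\}$. The extension is Lorentzian near $x_0=x_1=0$, and hence on the whole collar, for small $\varepsilon$, by boost invariance. It is Ricci-flat by analyticity. The Killing field $\partial_T=\kappa(x_1\partial_{x_0}+x_0\partial_{x_1})$ generates the bifurcate horizon $\{x_0=\pm x_1\}$.

The identification $\exp(2\pi\xi)=\mathrm{id}$ acts on the collar by a boost combined with a nonzero translation in $Z$. This action is free and proper, and the bifurcation surface in the quotient is $S^1\times S^{n+1}$.

**Causality.** Let $v$ be a future causal vector. In $r\le\rho$, the bound $|h|_{\hat g}=o(1)$ gives
$$dZ(v)^2+b(v,v)\le(1+o(1))V^2dT(v)^2 .$$
There $dt=\cosh\alpha\,dT+\sinh\alpha\,dZ$, up to constant coefficients of size $o(1)$. Hence $dt(v)\gtrsim V^{-1}|v|_{\hat g}$. Elsewhere $g=\eta+o(1)$, and the same bound holds if $V$ is extended with values in $[\frac12,1]$. The metric $V^{-2}\hat g$ is complete on $M$. So $t$ increases from $-\infty$ to $\infty$ along every inextendible causal curve, and its level sets are Cauchy surfaces.

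Any path in $M$ can be made future or past timelike by moving it fast enough along the $G$-orbits in the direction $\pm u$. These orbits preserve $|x|$. So every point of $M$ lies in both the past and the future of the asymptotic region. Future causal curves cross each null hypersurface $\{x_0=\pm x_1\}$ in one direction only, so no other point of the extension does. This proves (b).

**Charges.** In vacuum the Komar integrals may be evaluated on $\{t=0,\ r=2\}$. There $g=g_s+o(1)$ in $C^1$, and
$$\partial_t=\cosh\alpha\,\partial_T-\sinh\alpha\,\partial_Z+o(1),\qquad \xi/L=-\sinh\alpha\,\partial_T+\cosh\alpha\,\partial_Z+o(1).$$
For $g_s$, the form $*d\partial_Z^\flat$ vanishes, and $*d\partial_T^\flat$ has flux $4n\omega$ per unit of $Z$. A $U(1)$ orbit advances $Z$ by $2\pi L(\cosh\alpha+o(1))$. With Newton's constant equal to $1$,
$$\mathfrak M\sim\frac{n+2}{16\pi(n+1)}\,8\pi n\omega L\cosh^2\alpha,\qquad \mathfrak J\sim\frac{8\pi n\omega L^2}{16\pi}\sinh\alpha\cosh\alpha,\qquad\Omega\sim\frac{\tanh\alpha}L .$$
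Since $\sinh^2\alpha\to1/n$, this proves (d).

## 9. Proof of (c)

A Killing field satisfies the transport equation $\nabla\nabla Y=\mathrm{Riem}*Y$. Integrating it along rays gives two standard facts (compare [BC]).

**(K1)** Suppose a Killing field of $g$ or of $g_s$ is $O(\mathrm{radius}^{-\delta})$, with derivative $O(\mathrm{radius}^{-1-\delta})$. Then it vanishes.

Indeed, let $m(a)$ be the supremum of $r^\delta(|Y|+r|\nabla Y|)$ on the part $r\ge a$ of a ray, where $r$ denotes the radius. Integrating from infinity gives $m(a)\le Ca^{-1}m(a)$. So $m(a)=0$ for large $a$.

**(K2)** For each Killing field $Y$ of $g$ there is a Minkowski Killing field $Y_0$ with $Y-Y_0=O(|x|^{-1})$ and $\partial(Y-Y_0)=O(|x|^{-2})$, locally uniformly in $t$.

Indeed, (a) and Gronwall's inequality give $Y=O(|x|)$ and $\partial Y=O(1)$. The transport equation then gives $\partial^2Y=O(|x|^{-3})$, which we integrate twice.

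**Reduction to fields without boosts.** It suffices to prove (c) for those $Y$ whose $Y_0$ contains no boost. If $Y_0$ did contain one, then $[\partial_t,Y]$ would be a Killing field asymptotic to a nonzero spatial translation, which that case excludes. When $Y_0$ has no boost, (K1) and (K2) give $[\partial_t,Y]=0$.

Suppose that, along a sequence $\rho\to\infty$, there are such fields $Y$ outside $\mathbb R\partial_t\oplus\mathbb R\xi\oplus\mathfrak{so}(m)$. Subtracting elements of this algebra, we may assume that:

* $Y_0=a+Bx$ is purely spatial;
* the $\mathfrak{so}(m)$ block of the antisymmetric matrix $B$ vanishes;
* the function $\phi(\psi)=\langle Y_0(\gamma(\psi)),e(\psi)\rangle$ has mean zero.

Let $Y_0^\perp$ be the component of $Y_0$ normal to $\Gamma$. Since $B$ is antisymmetric, $\phi'=\langle Y_0^\perp,e'\rangle$. Hence
$$\sup_\Gamma|Y_0|\lesssim\sup_\Gamma|Y_0^\perp| . \tag{9.1}$$
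The $N_j$ are distinct and $p_j\ge d$. So the Fourier coefficients of $Y_0(\gamma(\psi))$ give $|B|\lesssim d^{-1}\sup_\Gamma|Y_0|$. Normalize $Y$ by
$$\sup_\Gamma|Y_0|+\sup_{R_0/2\le\sigma\le R_0}|Y|=1 . \tag{9.2}$$

**A uniform estimate.** Since $g$ is Ricci-flat, $\Box_gY=0$. On $\sigma\ge R_0/2$ we have
$$|g-\eta|_2\lesssim\sigma^{-n}\mathbf 1_{\{\sigma\le10L\}}+\rho^{-2n+\delta}w,\qquad |Y_0|_2\lesssim1+\sigma/d .$$
Using (4.1) and $d\ge\rho^{3/2}$, we get
$$\sigma^{2+\delta}|\Box_gY_0|_0\lesssim\sigma^\delta|g-\eta|_2\,(1+\sigma/d)\lesssim1+\frac{\rho^{3/4}}d+\frac{\rho^{1+\delta}}d\lesssim1 .$$
Apply Lemma 3 to $Y-Y_0$, with $\mathcal D=\Box_g$ and weight $\sigma^{-\delta}$. It gives
$$|Y-Y_0|_2\lesssim\sigma^{-\delta}\qquad\text{on }\sigma\ge R_0, \tag{9.3}$$
uniformly in $\rho$.

**Passing to the string.** Choose any sequence of base points on the curves $\Gamma$, and centre the string coordinates there. Since $B\to0$, along a subsequence $Y_0$ converges locally to a constant vector $a_\infty$. By (9.3) and the transport equation, $Y$ converges locally on $\{r>R_0/4\}$ to a Killing field $Y_\infty$ of $g_s$. The difference $Y_\infty-a_\infty$ is $O(r^{-\delta})$, with derivative $O(r^{-1-\delta})$.

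The invariant $|\mathrm{Riem}(g_s)|^2$ is a function of $r$ with nonzero derivative, so $Y_\infty(r)=0$. Letting $r\to\infty$ shows that $a_\infty\in\operatorname{span}(\partial_T,\partial_Z)$. Then $Y_\infty-a_\infty$ is a Killing field, and (K1) gives $Y_\infty=a_\infty$.

The base points were arbitrary, so $\sup_\Gamma|Y_0^\perp|\to0$. By (9.1), $\sup_\Gamma|Y_0|\to0$. Thus every limit $Y_\infty=a_\infty$ is zero, and the second term in (9.2) also tends to zero. This contradicts (9.2), which proves (c) and completes the proof of the Theorem. ∎
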